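\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{them}{Theorem}[section]
\newtheorem{pro}[them]{Proposition}
\newtheorem{cor}[them]{Corollary}
\newtheorem{lem}[them]{Lemma}

\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\co}{\mathsf{c}}
\newcommand{\si}{\mathsf{s}}
\newcommand{\BM}{\mathsf{BM}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\MCP}{\mathsf{MCP}}
\renewcommand{\d}{\mathsf{d}}

\title{Infinitesimally Hilbertian spaces with a Brunn--Minkowski inequality are $\RCD$ spaces.}
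\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an infinitesimally Hilbertian metric measure space satisfies the Brunn--Minkowski inequality $\BM(K,N)$ if and only if it is an $\RCD(K,N)$ space. No smoothness, non-branching property or a priori curvature bound is assumed. The main step attaches a Jacobi curve to almost every geodesic of an infinitesimally Hilbertian space with the measure contraction property.
\end{abstract}

\noindent\textbf{\textit{MSC (2020)---}} 53C23, 53C17, 49Q22, 30L99

\section{Statement of the results}

In this paper $(\X,\d)$ is a complete separable metric space with more than one point, and $\mu$ is a Borel measure of full support, finite on bounded sets. The space is \emph{infinitesimally Hilbertian} if its Sobolev space $W^{1,2}$ is a Hilbert space \cite{AGS,Gi}. This first order condition involves no curvature. It holds for instance on every complete subRiemannian manifold, whatever the measure \cite{LLP}. An $\RCD(K,N)$ space is an infinitesimally Hilbertian space that satisfies the curvature-dimension condition $\CD(K,N)$ of Lott, Sturm and Villani \cite{LV,St}.

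The condition $\CD(K,N)$ is formulated with optimal transportation. One of its first consequences is a Brunn--Minkowski inequality, which only involves distances and volumes. Juillet \cite{Ju09,Ju} showed that this consequence already excludes the strictly subRiemannian structures. Magnabosco, Portinale and Rossi \cite{MPR1} showed that on weighted Riemannian manifolds it is equivalent to $\CD(K,N)$, and they asked for an extension to non-smooth spaces. Our aim is to determine all the infinitesimally Hilbertian spaces in which it holds.

Geodesics are minimizing and have constant speed. The \emph{mid set} $\M^t(A,B)$ consists of the points $\gamma_t$, where $\gamma$ is a geodesic with $\gamma_0\in A$ and $\gamma_1\in B$. For $K\in\R$ and $N\in]1,\infty[$ we set
\[\co(\theta)=\cos\big(\theta\sqrt{K/N}\big),\qquad \si(\theta)=\frac{\sin(\theta\sqrt{K/N})}{\theta\sqrt{K/N}},\qquad \sigma^{(t)}_{K,N}(\theta)=t\,\frac{\si(t\theta)}{\si(\theta)},\]
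with the usual meaning if $K\theta^2\le0$, and $\sigma^{(t)}_{K,N}(\theta)=+\infty$ if $K\theta^2\ge N\pi^2$. The coefficient $\tau^{(t)}_{K,N}=t^{1/N}(\sigma^{(t)}_{K,N-1})^{1-1/N}$ is at least $\sigma^{(t)}_{K,N}$. The inequality $\BM(K,N)$ states that, for all nonempty Borel sets $A,B$ and all $t\in]0,1[$,
\[\mu(\M^t(A,B))^{1/N}\ge\tau^{(1-t)}_{K,N}(\Theta)\,\mu(A)^{1/N}+\tau^{(t)}_{K,N}(\Theta)\,\mu(B)^{1/N}.\]
Here $\Theta$ is the infimum of $\d$ on $A\times B$ if $K\ge0$, and its supremum if $K<0$.

\begin{them}\label{thm:main}
Let $K\in\R$ and $N\in]1,\infty[$. An infinitesimally Hilbertian space satisfies $\BM(K,N)$ if and only if it is an $\RCD(K,N)$ space.
\end{them}

Two remarks complete the statement.
\begin{itemize}
\item That $\CD(K,N)$ implies $\BM(K,N)$ is due to Sturm \cite{St}. We prove the converse, with the same $K$ and $N$.
\item The space is not assumed to be rectifiable, to be essentially non-branching, or to satisfy a curvature-dimension condition with other parameters. In particular no second order calculus is available at the start.
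\end{itemize}

The theory of $\RCD$ spaces \cite{EKS,Gi2,MN} therefore applies under a hypothesis on mid sets alone. For example:

\begin{cor}
An infinitesimally Hilbertian space with $\BM(K,N)$ is rectifiable and satisfies the Bochner inequality of parameters $(K,N)$. If $K=0$ and it contains a line, it splits off a factor $\R$. Its product with an infinitesimally Hilbertian space with $\BM(K,N')$ satisfies $\BM(K,N+N')$.
\end{cor}

A space with $\BM(K,N)$ is proper and geodesic \cite{St,MPR2}, and $K\d^2\le(N-1)\pi^2$. Taking a point for $A$, we see that for every bounded set there is an exponent $N_0$ such that
\begin{align}\label{eq:mc}
\mu(\M^t(x,B))\ge t^{N_0}\mu(B)
\end{align}
for all points $x$ and compact subsets $B$ of this set. Ohta's property $\MCP(K,N)$ \cite{Oh} also implies \eqref{eq:mc}.

Most of our work only uses \eqref{eq:mc}, which holds in the Heisenberg group. We will see that in the Hilbertian case it makes the contraction $y\mapsto\M^t(x,y)$ single valued almost everywhere. We denote by $\beta_t(x,y)$ the Jacobian determinant of this map with respect to $\mu$. We will also see that Cheeger's differentiable structure exists, and we denote by $n(x)$ its dimension at $x$.

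\begin{them}\label{thm:jacobi}
Let $\X$ be a proper, geodesic, infinitesimally Hilbertian space satisfying \eqref{eq:mc}. For almost every pair of points, joined by the geodesic $\gamma:[0,1]\to\X$, there exist an integer $k$, a positive locally Lipschitz function $h$ on $]0,1[$ and a locally absolutely continuous curve $(R_t)_{0<t<1}$ of symmetric $k\times k$ matrices with the following properties. We write $R_{s,t}=R_t-R_s$ and $\lambda=(t-s)/(u-s)$.
\begin{enumerate}
\item $R_{s,t}$ is positive definite for $s<t$, and $\dot R_t$ has rank at most $n(\gamma_t)$ for almost every $t$.
\item For all rational $0<s<t<u<1$,
\[\beta_\lambda(\gamma_s,\gamma_u)=\frac{h_t\det R_{s,t}}{h_u\det R_{s,u}},\qquad \beta_{1-\lambda}(\gamma_u,\gamma_s)=\frac{h_t\det R_{t,u}}{h_s\det R_{s,u}}.\]
\item Assume $\BM(K,N)$. Let $0<s<t<u<1$, and let $Y$ be symmetric with $R_{s,u}^{-1}+Y$ positive definite. Then $j(t)=h_t\det(I+R_{s,t}Y)$ satisfies
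\[j(t)^{1/N}\ge\sigma_{K,N}^{(1-\lambda)}(\d(\gamma_s,\gamma_u))\,j(s)^{1/N}+\sigma_{K,N}^{(\lambda)}(\d(\gamma_s,\gamma_u))\,j(u)^{1/N}.\]
\end{enumerate}
\end{them}

Section \ref{sec:tools} contains estimates on the excess in the triangle inequality, and shows that $\d^2$ has a mixed second derivative. In Section \ref{sec:jacobi} we use them to prove that an infinitely thin tube around a typical geodesic is a vector space in which the mid point map is linear. This gives Theorem \ref{thm:jacobi}. The geodesics of an optimal transport form a negligible family, so a further argument is needed for Theorem \ref{thm:main}. It is given in Section \ref{sec:main}. The last section discusses related work.

\section{Contractions and excess}\label{sec:tools}

In this section and the next, $\X$ is as in Theorem \ref{thm:jacobi}. By \eqref{eq:mc}, $\mu$ is doubling on bounded sets and $\mu(\B(x,r))\ge r^{N_0}/C$ for $r\le1$. Constants may depend on a bounded set containing the given points, and on upper and lower bounds for the gaps between the given times.

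We set $c(x,y)=c_x(y)=\d(x,y)^2/2$. The notation $\Delta f\le\psi$ means that $-\int\langle\nabla f,\nabla g\rangle\dd\mu\le\int\psi g\,\dd\mu$ for every Lipschitz $g\ge0$ with compact support. If $\Delta f\le C$ then $\Delta f$ is a Radon measure, and this bound is stable under taking the minimum of two functions.

An \emph{event} is a pair $P=(x,s)\in\X\times\R$. We identify it with $x$ when the time is understood. If $Q=(y,t)$ with $t>s$, the \emph{action} is $\A(P,Q)=c(x,y)/(t-s)$. The \emph{excess} of events with increasing times is
\[e(P_1,\dots,P_l)=\sum_{i<l}\A(P_i,P_{i+1})-\A(P_1,P_l)\ge0.\]
It vanishes exactly when the events lie on a geodesic. Deleting an event does not increase it, and inserting $Z$ between $P_i$ and $P_{i+1}$ adds $e(P_i,Z,P_{i+1})$.

The first lemma is Gigli's Laplacian comparison \cite{Gi}. We check that \eqref{eq:mc} is enough for it.

\begin{lem}\label{lem:lap}
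We have $|\nabla c_z|=\d(z,\cdot)$ almost everywhere, and $\Delta c_z\le C$ on bounded sets.
\end{lem}
\begin{proof}
By \eqref{eq:mc} and Strassen's marriage theorem, a compactly supported measure bounded by $L\mu$ can be moved, along geodesics to $z$ and with ratio $t$, to a measure bounded by $Lt^{-N_0}\mu$. Let $B$ be a closed ball. Iterating on finer and finer subdivisions, we get in the limit a measure on geodesics $\gamma$ starting from $z$ whose marginals $\rho_t\mu$ satisfy $\rho_1=1_B$ and $\rho_t\le t^{-N_0}$. Away from $t=0$ it is a test plan. The upper gradient inequality for $c_z+\eta g$, with $\eta=0$ and then $\eta\to0^\pm$, gives $|\nabla c_z|(\gamma_t)=\d(z,\gamma_t)$ and $\frac{\dd}{\dd t}g(\gamma_t)=t^{-1}\langle\nabla g,\nabla c_z\rangle(\gamma_t)$. If $g\ge0$ is supported in $B$, it follows that
\[-\int_t^1\!\!\int\langle\nabla g,\nabla c_z\rangle\rho_\tau\,\dd\mu\,\frac{\dd\tau}{\tau}\le(t^{-N_0}-1)\int g\,\dd\mu.\]
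Both claims follow, since $\rho_t\to1_B$ weakly as $t\to1$.
\end{proof}

In particular $\partial_t\A(P,\cdot)=-\frac12|\nabla\A(P,\cdot)|^2$ and $\partial_t\A(\cdot,Q)=\frac12|\nabla\A(\cdot,Q)|^2$.

\begin{lem}\label{lem:branch}
Let $p$ be an event at time $0$ and $q_1,q_2$ events at time $1$. Set $e_i=e(p,\cdot,q_i)$, $f=e_1+e_2$ and
\[F(t)=\int_{\{f(\cdot,t)\le1\}}(f(\cdot,t)+\eta)^{-a}\,\dd\mu,\qquad a=N_0+1.\]
For $0<s<t<1$ we have $F(s)\le C(F(t)+1)$, with $C$ independent of $\eta\in]0,1]$. Moreover, geodesics do not branch.
\end{lem}
\begin{proof}
Let $u=f+\eta$ and let $\chi$ be a Lipschitz cut-off function equal to $1$ on the bounded set $\{f\le1\}$. Up to a bounded error we may replace $F$ by $\int\chi u^{-a}$. All the terms containing $\nabla\chi$ below are bounded.

Testing $\Delta f\le C$ with $\chi u^{-a}$ gives $\int\chi u^{-a-1}|\nabla f|^2\le C(F+1)$. Testing $\Delta e_i\le C$ with $\chi(u-e_i)u^{-a-1}$ gives
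\[\int\chi u^{-a-1}|\nabla e_i|^2\le C(F+1)+C\int\chi u^{-a-1}|\nabla f||\nabla e_i|,\]
so the left-hand side is also at most $C(F+1)$. Let $\A_i=\A(\cdot,q_i)$. We have $\partial_te_i=\langle\nabla e_i,\nabla\A_i\rangle-\frac12|\nabla e_i|^2$ and $\nabla\A_2-\nabla\A_1=\nabla e_2-\nabla e_1$. Hence $\partial_tf\le\langle\nabla f,\nabla\A_1\rangle+|\nabla e_1|^2+|\nabla e_2|^2$. Since $\Delta\A_1\le C$,
\[F'\ge\int\langle\nabla(\chi u^{-a}),\nabla\A_1\rangle-C(F+1)\ge-C(F+1).\]
This proves the inequality.

Suppose that two geodesics from $p$ to $q_1$ and $q_2$ coincide up to time $s$. The Lipschitz function $f(\cdot,s)$ has a zero, so $F(s)\ge1/(C\eta)$. Letting $\eta\to0$, we see that $f(\cdot,t)$ has a zero for every $t\in]s,1[$. This zero is at distance $O(1-t)$ from both $q_1$ and $q_2$, so $q_1=q_2$. The same applies to the restrictions of the two geodesics.
\end{proof}

\paragraph{Rays}
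A \emph{potential} is a family $\varphi_t(x)=\min_{z\in Z}[\varphi_0(z)+c(z,x)/t]$, $t>0$, where $Z$ is compact and $\varphi_0$ is continuous. A \emph{ray} is a geodesic $\gamma:[0,t]\to\X$ such that $\gamma_0$ realizes the minimum for $x=\gamma_t$. The concatenation of two rays meeting at an interior time is a ray, so these rays coincide by Lemma \ref{lem:branch}.

The rays that end at time $t$ in a compact set $B$ cover at time $s<t$ a set of measure at least $(s/t)^{N_0}\mu(B)$. Indeed, for finite $Z$ we split $B$ according to the minimizer and add the inequalities \eqref{eq:mc}, the images being disjoint. The general case follows by approximation of $Z$, because the measure of compact sets is upper semicontinuous. This argument comes from \cite{CH}.

Letting $t\downarrow s$, we deduce that at any given time almost every point lies on a ray that can be prolonged. This ray is unique. It defines injective maps $T_{t,s}:\gamma_t\mapsto\gamma_s$. Reversed in time, the rays defined on $[0,t']$ are rays of a potential generated by $-\varphi_{t'}$. Hence $T_{t,s}$ preserves negligible sets in both directions, and on the rays that extend to $t'>t$ its Jacobian determinant satisfies
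\begin{align}\label{eq:J}
\Big(\frac st\Big)^{N_0}\le J_{t,s}\le\Big(\frac{t'-s}{t'-t}\Big)^{N_0}.
\end{align}
By the chain rule, $\log J_{t,s}$ has a version that is locally Lipschitz in $s$.

When $Z=\{x\}$ we have $J_{1,t}(y)=\beta_t(x,y)$. Applying the above at each end, we see that almost every pair of points is joined by a unique geodesic $\gamma$, which can be prolonged on both sides. Moreover $(\gamma_0,\gamma_1)\mapsto(\gamma_s,\gamma_u)$ preserves negligible sets in both directions, and it sends $\mu\otimes\mu$ locally to a measure with bounded density.

\paragraph{Charts}
Uniqueness of almost every geodesic and \eqref{eq:J} imply a local $(1,1)$-Poincar\'e inequality \cite{vR}. Cheeger's theory \cite{Ch} therefore applies, and the coordinates of the charts can be chosen among the functions $c_z$ \cite{Ke}. If $x$ belongs to the chart $\pi$, let $\Gamma$ be the Gram matrix of $\nabla\pi$ and
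\[\delta_x(x')=\Gamma(x)^{-1/2}(\pi(x')-\pi(x))\in\R^{n(x)}.\]
We read gradients in the orthonormal frame $\Gamma^{-1/2}\nabla\pi$. A Lipschitz function then satisfies $f(x')=f(x)+\langle\nabla f(x),\delta_x(x')\rangle+o(\d(x,x'))$ at almost every $x$, and $|\nabla f|$ is its pointwise Lipschitz constant. For Sobolev functions the expansion holds for $x'$ in a set of density one at $x$. For almost every $x$, the set $r^{-1}\delta_x(\B(x,r))$ converges to the unit ball of $\R^{n(x)}$ as $r\to0$ \cite{CKS}.

\begin{lem}\label{lem:vel}
Let $\varphi$ be a potential and $t>0$. For almost every $x$ we have $\delta_x(T_{t,t-\tau}x)=-\tau\nabla\varphi_t(x)+o(\tau)$. Moreover $\Delta\varphi_t\le\kappa_t$, where
\[\kappa_t=\limsup_{\tau\downarrow0}\frac{1-J_{t,t-\tau}}\tau\le \frac{N_0}t.\]
\end{lem}
\begin{proof}
Let $\ell$ be the speed of the ray ending at $x$. The minimizer being unique, $|\nabla\varphi_t|(x)\le\ell$. Since $\varphi_t(T_{t,t-\tau}x)\le\varphi_t(x)-\tau\ell^2+o(\tau)$, every limit $w$ of $\delta_x(T_{t,t-\tau}x)/\tau$ satisfies $|w|\le\ell$ and $\langle\nabla\varphi_t,w\rangle\le-\ell^2$. Hence $w=-\nabla\varphi_t$.

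Let $\hat J=\min(J_{t,t-\tau},1+L\tau)$, which tends uniformly to $1$. For $g\ge0$ we have $\int(g\circ T_{t,t-\tau}-g)\hat J\le\int g(1-\hat J)$. Dividing by $\tau$ and using Fatou's lemma gives $\Delta\varphi_t\le\max(\kappa_t,-L)$, and we let $L\to\infty$.
\end{proof}

Thus almost every geodesic $\zeta$ ending at an event $q$ has velocity $-\nabla\A(\cdot,q)$. For $f=e(P,\cdot,P')$ this yields, at almost every time,
\begin{align}\label{eq:der}
\frac{\dd}{\dd\tau}f(\zeta_\tau,\tau)=\frac12|\nabla f|^2-\langle\nabla f,\nabla e(P,\cdot,q)\rangle .
\end{align}
For $P'=q$ the right-hand side is $-\frac12|\nabla f|^2$.

\paragraph{Elliptic estimates}
We use the standard regularity theory of doubling spaces with a Poincar\'e inequality \cite{BB}.\footnote{Constant right-hand sides reduce to the homogeneous case by considering $f(x)-C\tau^2/2$ on $\X\times\R$.} Solutions of $\Delta f=\mathrm{const}$ satisfy Harnack's inequality, and by Gehring's lemma their gradient is locally bounded in $L^{b}$ for some $b>2$. For supersolutions, the weak Harnack inequality provides $b'>1$ such that, if $f\ge0$, $\Delta f\le C$ and $f(x)\le Lr^2$, then
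\begin{align}\label{eq:harnack}
\int_{\B(x,r)}(f/r^2)^{b'}+(|\nabla f|/r)^{b'}\,\dd\mu\le C_L\,\mu(\B(x,r)).
\end{align}
It follows that $|\Delta f|(\B(x,r))\le C_L\,\mu(\B(x,r))$.

We also use a truncation argument of Boccardo and Murat \cite{BoM}. Let $u$ be Lipschitz with measure Laplacian. Testing $\Delta u$ with a cut-off function times $\max(-\eta,\min(u,\eta))$ gives
\begin{align}\label{eq:trunc}
\int_{\B(x,r)\cap\{|u|<\eta\}}|\nabla u|^2\le\eta\Big(|\Delta u|(\B(x,2r))+\frac1r\int_{\B(x,2r)}|\nabla u|\Big).
\end{align}
We apply it to $u=f-r^2g(\delta_x/r)$, where $g$ is $\mathcal C^2$ and $f$ is a difference of functions as in \eqref{eq:harnack}. The bracket is then $O(\mu(\B(x,r)))$. So, where $f/r^2$ is close to $g(\delta_x/r)$, the gradient $\nabla f/r$ is close in measure to $(\nabla g)(\delta_x/r)$.

\paragraph{Volume of the sections}
The \emph{section} of $(P,Q)$ at time $t$ and level $\eta$ is the set $\{x:e(P,(x,t),Q)\le\eta\}$. Contracting toward $P$ or $Q$ shows that the sections of a given level at two intermediate times have comparable measures. We denote by $V(P,Q;\eta)$ the measure at the middle time. The next estimate, which also holds with time reversed, is the basis of Section \ref{sec:jacobi}.

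\begin{pro}\label{pro:vol}
Let $u$ be a time later than that of $Q$, and $1\le L\le1/\eta$. The set $W=\{y:e(P,Q,(y,u))\le L\eta\}$ satisfies
\[\mu(W)\le CL^{N_0}V(P,Q;\eta).\]
\end{pro}
\begin{proof}
Let $f=e(P,\cdot,Q)$, let $s$ be the middle time, and set $I(\lambda)=\int(\lambda-f(\cdot,s))_+\dd\mu>0$ for $0<\lambda\le\eta$. Its left derivative is $I'(\lambda)=\mu\{f(\cdot,s)<\lambda\}$. Define $\tau=\tau(\lambda)$ by $\tau^{N_0}=C_1I'(\lambda)/\mu(W)$, with $C_1$ large. If $\tau(\eta)$ exceeds a small fixed constant there is nothing to prove, so we assume that $\tau(\lambda)$ is small for all $\lambda$.

For $f(x,s)<\lambda$ and $y\in W$, let $\zeta$ be the geodesic from $(x,s)$ to $(y,u)$, and let $w$ be the gradient of $e(P,\cdot,y)$ along $\zeta$. By \eqref{eq:der},
\[\frac12\int|w|^2=e(P,x,y)\le f(x,s)+L\eta\le2L\eta.\]
Let $y$ be uniformly distributed in $W$. For fixed $x$, the law of $\zeta_{s+\tau}$ has density at most $C\tau^{-N_0}/\mu(W)$. By the choice of $C_1$, we thus have $f(\zeta_{s+\tau},s+\tau)\ge\lambda$ with probability at least $1/2$. Using \eqref{eq:der} again,
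\[\frac{\lambda-f(x,s)}2\le\mathbb E\int_s^{s+\tau}\big(|\nabla f||w|+|\nabla f|^2\big)1_{\{f<\lambda\}}\,\dd t.\]
We integrate this in $x$. For fixed $y$, the map $x\mapsto\zeta_t$ sends $\mu$ to a measure bounded by $C\mu$. Testing $\Delta f\le C$ with $(\lambda-f)_+$ gives $\int_{\{f<\lambda\}}|\nabla f|^2\le CI(\lambda)$ at all times near $s$. Therefore
\[I\le C\sqrt{\tau I}\sqrt{L\eta I'}+C\tau I.\]
As $\tau$ is small, $I\le CL\eta\,\tau I'=CL\eta\,\mu(W)^{-1/N_0}(I')^{1+1/N_0}$. This is a lower bound on the derivative of $I^{1/(N_0+1)}$. Integrating it from $0$ to $\eta$ gives $I(\eta)\ge\eta\mu(W)/(CL^{N_0})$. Finally $I(\eta)\le\eta V(P,Q;\eta)$.
\end{proof}

If $e(P,Q,Q')=0$, the sections of each of the pairs $(P,Q)$ and $(Q,Q')$ are contained in the sets $W$ attached to the other pair. Hence $V(P,Q;L\eta)\le CL^{N_0}V(P,Q;\eta)$ whenever a geodesic from $P$ to $Q$ can be prolonged for a definite time.

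\begin{lem}\label{lem:overlap}
In the situation of Lemma \ref{lem:branch}, assume that $e(p,q_1,q')=0$ for some later event $q'$, and that $f(P)\le\eta$ for an event $P$ at time $s$. If $\eta$ is small, then $\mu\{f(\cdot,t)\le C\eta\}\ge V(p,q_1;\eta)/C$.
\end{lem}
\begin{proof}
Let $V_0=V(p,P;\eta)\ge\eta^{N_0}/C$. Since $e(p,P,q_1,q')\le\eta$, Proposition \ref{pro:vol} gives $V(p,q_1;L\eta)\le CL^{N_0}V(q_1,q';\eta)\le CL^{N_0}V_0$. On the section of $(p,P)$ of level $\eta$ we have $f\le3\eta$. So $F(s/2)\ge V_0(4\eta)^{-a}$, and $F(t)\ge V_0\eta^{-a}/C$ by Lemma \ref{lem:branch}. By a dyadic decomposition, the set $\{f>L\eta\}$ contributes at most $CL^{-1}V_0\eta^{-a}$ to $F(t)$. It remains to choose $L$ large.
\end{proof}

\begin{lem}[Mixed derivative]\label{lem:mixed}
For almost every $(x,y)$ there is a matrix $M(x,y)$ such that
\begin{align*}
\nabla_yc(x',y)&=\nabla_yc(x,y)+M(x,y)^{T}\delta_x(x')+o(\d(x,x')),\\
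\nabla_xc(x,y')&=\nabla_xc(x,y)+M(x,y)\,\delta_y(y')+o(\d(y,y')),
\end{align*}
for $x'$ and $y'$ in sets of density one at $x$ and $y$. For $\eta>0$, the function $M$ is square integrable on any bounded set $G$ of pairs whose geodesic extends from $[0,1]$ to $[-\eta,1+\eta]$.
\end{lem}
\begin{proof}
We regularize $c$ by a double obstacle problem, as Gigli and Mosconi do for Kantorovich potentials \cite{GM}. Let
\[c^-(x,y)=\sup_{p,q}\Big(\frac{c(p,q)}{1+2\eta}-\frac{c(p,x)+c(y,q)}\eta\Big)_+,\]
where $p,q$ range over a large ball. Then $c^-\le c$ with equality on $G$, and $c^-$ has compact support. Let $c^+$ be the minimum of $c$, $L\,\d(x,\X\setminus B)^2$ and $L\,\d(y,\X\setminus B)^2$, where the ball $B$ and the number $L$ are so large that $c^-\le c^+$. For the operator $\mathcal L=\Delta_x+\Delta_y$ of $L^2(\mu\otimes\mu)$ we have $\mathcal Lc^+\le\psi$ and $\mathcal Lc^-\ge-\psi$, with $\psi\ge0$ bounded and compactly supported.

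Let $u_j$ minimize $\int|\nabla_xu|^2+|\nabla_yu|^2+j(u-c^+)_+^2+j(c^--u)_+^2$. Then $\mathcal Lu_j=j(u_j-c^+)_+-j(c^--u_j)_+$. Testing this equation with each of its two terms shows that their $L^2$ norms are at most $\|\psi\|_2$. A weak limit $\tilde c$ of $(u_j)$ thus lies in the domain of $\mathcal L$, and between $c^-$ and $c^+$. By the spectral theorem,
\[\|\nabla_x\nabla_y\tilde c\|_2^2=\int\Delta_x\tilde c\;\Delta_y\tilde c\le\|\mathcal L\tilde c\|_2^2.\]
So $\nabla_y\tilde c(\cdot,y)$ and $\nabla_x\tilde c(x,\cdot)$ are Sobolev functions, for almost all $y$ and $x$. The gradients of $c$ and $\tilde c$ agree almost everywhere on $G$, where we set $M=\nabla_x\nabla_y\tilde c$. Countably many sets $G$ cover almost all pairs.
\end{proof}

\section{Proof of Theorem \ref{thm:jacobi}}\label{sec:jacobi}

We study the events whose excess with respect to $\gamma$ is of order $\eps^2$. To avoid extracting subsequences we fix a positive \emph{infinitesimal} $\eps$ and work with Loeb measures \cite{AFHL}. Points and times are now nonstandard, and $\approx$ means infinitely close. We use the following facts.
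\begin{itemize}
\item Keisler's Fubini theorem holds, for negligible sets and for S-integrable functions. Recall that $F$ is S-integrable if $\int_{\{|F|>H\}}|F|\approx0$ for every unlimited $H$. Its integral is then infinitely close to the Loeb integral of its standard part.
\item A Borel function on $\X^2$ takes infinitely close values at almost every limited pair and at its standard part \cite{An}.
\item By Egorov's theorem, a limit as $r\to0$ that holds almost everywhere on $\X^2$ holds, at almost every limited pair, at all infinitesimal scales.
\end{itemize}
We say \emph{typical} for almost every. We set $E=e/\eps^2$ and $\D=\eps\nabla$.

\paragraph{Chains}
A sequence of $l\ge2$ events is a \emph{chain} if one can add an event before it and an event after it, in such a way that the $l+2$ events and their total excess $E$ are limited and no time gap is infinitesimal. For given times, the chains for which these bounds hold with an integer $L$ form an internal set $\mathcal C_L$.

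Proposition \ref{pro:vol} compares the sections of any two events of a chain with those of the added end segments, in both directions. Hence all the volumes $V(P_i,P_j;\lambda\eps^2)$, with $\lambda>0$ standard, are comparable to $v=V(P_1,P_l;\eps^2)$. We endow $\bigcup_L\mathcal C_L$ with the Loeb measure of $v^{2-l}\mu^{\otimes l}$. For $l=2$ this is the Loeb measure of $\mu\otimes\mu$, and a typical pair is a chain.

The following operations have bounded density from $\mathcal C_L$ to $\mathcal C_{L'}$. They therefore turn typical chains into typical chains.
\begin{enumerate}
\item Deleting an event, by Proposition \ref{pro:vol}. Conversely, a chain can be completed by a non-negligible set of events, at an intermediate time or at a time close enough to its ends.
\item Moving an event along the geodesic to one of its neighbours, by \eqref{eq:J}.
\item Replacing an event $P$ by a uniformly distributed point of $\B(P,L\eps)$. The result is almost surely a chain by \eqref{eq:harnack}. Since $\mu$ is doubling, the old and new chains play symmetric roles as far as negligible sets are concerned.
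\end{enumerate}

Let $p$ and $q$ be typical events at times $0$ and $1$, and let $\gamma$ be the geodesic between their standard parts. The \emph{slice} $S_t$ is the set of events $Q$ at time $t$ such that $E(p,Q,q)$ is limited. It carries the Loeb measure of $\mu/v$, and its points are infinitely close to $\gamma_t$. We write $M_{r,\tau}=M(\gamma_r,\gamma_\tau)/(\tau-r)$, taking standard parts of the times. By Lemma \ref{lem:mixed}, this kernel is square integrable on $[0,s]\times[t,1]$ for all standard $s<t$.

\begin{lem}\label{lem:integrable}
The function $|\D_ZE(P,Z,Q)|^2$ is S-integrable on every set $\mathcal C_L$ of chains $(P,Z,Q)$.
\end{lem}
\begin{proof}
Let $f=E(P,\cdot,Q)$. We divide distances by $\eps$, denote by $B_\rho$ the balls centred at $Z$, and normalize the measure of $B_1$. By Caccioppoli's inequality, $\int_{B_1\cap\{f\le L\}}|\D f|^2$ is uniformly bounded.

For a typical chain, Lebesgue's differentiation theorem applied to $\Delta c_P$ and $\Delta c_Q$ gives a limited constant $\kappa$ such that $\Delta f-\kappa\mu$ has infinitesimal mass on $B_4$. Let $f_0$ solve $\Delta f_0=\kappa$ in $B_4$ with the boundary values of $f$. Every limited truncation of $f-f_0$ has infinitesimal energy, so $f\approx f_0$ almost everywhere. We have $f_0\ge-C$, so $f_0$ is bounded on $B_2$ by \eqref{eq:harnack} and Harnack's inequality. Hence $\D f_0$ is bounded in $L^b(B_1)$ with $b>2$, and $|\D f|^21_{\{f\le L\}}$ is S-integrable on $B_1$.

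Let $F=|\D f|^21_{\{f\le L,\,|\D f|>H\}}$ with $H$ unlimited. Its average on $B_1$ is bounded, and infinitesimal for typical chains. By \eqref{eq:harnack}, at least half of the unit ball around a point of $\{f\le L\}$ lies in $\{f\le L'\}$. So the integral of $F$ is at most $C$ times the integral of these averages over $Z\in\{f\le L'\}$. After integration in $(P,Q)$ it is infinitesimal.
\end{proof}

\paragraph{The linearized equations}
For an event $P$ earlier than $Q$, we denote by $a(P,Q)$ and $b(P,Q)$ the standard parts of $\D_PE(p,P,Q)$ and $\D_QE(P,Q,q)$.

\begin{lem}\label{lem:path}
Let $P,Q,q$ be events at times $s<t<1$, and let $\zeta$ be the geodesic from $Q$ to $q$.
\begin{enumerate}
\item For typical $(p,q)$ and $(P,Q)\in S_s\times S_t$, and every integer $L$, the function $\tau\mapsto\min(E(P,\zeta_\tau,q),L)$ takes infinitely close values at infinitely close times.
\item For a typical chain $(P,Q,q)$,
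\[E(P,Q,q)\approx\frac12\int_t^1|b(P,\zeta_\tau)|^2\dd\tau,\qquad\D_PE(P,Q,q)\approx\int_t^1M_{s,\tau}\,b(P,\zeta_\tau)\dd\tau.\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $w_\tau$ be the gradient $\D E(P,\cdot,q)$ at $\zeta_\tau$. By \eqref{eq:der}, the derivative of $E(P,\zeta_\tau,q)$ is $-\frac12|w_\tau|^2$. We claim that, in the setting of 1, the function $|w_\tau|^2$ restricted to $\{E(P,\zeta_\tau,q)\le L\}$ is S-integrable in $(p,q,P,Q)$ for every $\tau$.

For $\tau\le(1+t)/2$, contraction of $Q$ toward $q$ shows that the chain $(P,\zeta_\tau,q)$ has bounded density, and Lemma \ref{lem:integrable} applies. For larger $\tau$ we complete $(p,q)$ to a typical chain $(p,q,q')$. Since $E(Q,\cdot,q)$ is minimal at $\zeta_\tau$, we have
\[w_\tau=\D E(P,\cdot,q')-\D E(Q,\cdot,q').\]
We contract $q$ toward $Q$ and integrate out the other events with Proposition \ref{pro:vol}. This shows that $(P,\zeta_\tau,q')$ and $(Q,\zeta_\tau,q')$ have bounded density, and the claim follows.

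By Fubini's theorem the same function is S-integrable in $\tau$ for typical $(p,q,P,Q)$. This proves 1. It also proves the first formula in 2, because a chain $(P,Q,q)$ can be completed by a non-negligible set of events $p$.

Let now $P'$ be typical in $\B(P,\eps)$ and $\delta=\delta_P(P')/\eps$. For almost every $\tau$ the pair $(P,\zeta_\tau)$ is typical, so Lemma \ref{lem:mixed} gives $b(P',\zeta_\tau)\approx b(P,\zeta_\tau)+M_{s,\tau}^T\delta$. Hence
\[E(P',Q,q)\approx\frac12\int_t^1|b(P,\zeta_\tau)+M_{s,\tau}^T\delta|^2\dd\tau,\]
which is a polynomial in $\delta$. Up to a limited constant, $E(\cdot,Q,q)$ is the difference of $E(p,\cdot,Q)$ and $E(p,\cdot,q)$. So \eqref{eq:trunc} allows us to differentiate in $\delta$. We obtain the second formula for the chain $(P',Q,q)$, and therefore for a typical chain.
\end{proof}

Fix a rational $s\in]0,1[$. Let $H_s$ be the Hilbert space of square integrable functions $r\mapsto f(r)\in\R^{n(\gamma_r)}$ on the Loeb interval $[0,s]$. It contains the usual separable $L^2$ space. For $\tau>s$ we define an operator on $H_s$ by
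\[(\mathcal K_\tau f)(r)=M_{r,\tau}\int_0^rM_{r',\tau}^Tf(r')\,\dd r'.\]
Its norm is locally integrable on $]s,1]$. Let $\Phi_t$ be the invertible operators solving $\Phi_t=I+\int_t^1\mathcal K_\tau\Phi_\tau\dd\tau$, and let $B_\tau=\Phi_\tau^{-1}M_{\cdot,\tau}:\R^{n(\gamma_\tau)}\to H_s$.

Let $P\in S_s$ and $Q\in S_t$, with $t>s$. With $\alpha$ the geodesic from $p$ to $P$ and $\zeta$ the geodesic from $Q$ to $q$, we set
\[\xi(P)=a(\alpha_\cdot,q)\in H_s,\qquad U(Q)=-\int_t^1B_\tau\,b(p,\zeta_\tau)\,\dd\tau .\]
The map $U$ takes its values in the usual $L^2$ space. We denote by $\sE(P,Q)\in[0,\infty]$ the standard part of $E(p,P,Q)$. It satisfies the triangle inequality, with equality along geodesics.

\begin{pro}\label{pro:quad}
For typical $(P,Q)\in S_s\times S_t$ we have
\[a(\alpha_\cdot,Q)=\Phi_t(\xi(P)-U(Q)),\qquad\sE(P,Q)=\frac12\|\Phi_t(\xi(P)-U(Q))\|^2.\]
In particular $\sE(P,Q)$ is finite. Moreover $\sE(P,q)=\frac12\|\xi(P)\|^2$.
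\end{pro}
\begin{proof}
Assume first that $\sE(P,Q)$ is finite. Then $(p,P,Q,q)$ is a typical chain, and so is $(p,\alpha_r,\zeta_\tau,q)$. Lemma \ref{lem:path} and its time reversal give
\begin{align*}
a(\alpha_r,\zeta_\tau)&=a(\alpha_r,q)+\int_\tau^1M_{r,\tau'}\,b(\alpha_r,\zeta_{\tau'})\,\dd\tau',\\
b(\alpha_r,\zeta_\tau)&=b(p,\zeta_\tau)+\int_0^rM_{r',\tau}^T\,a(\alpha_{r'},\zeta_\tau)\,\dd r'.
\end{align*}
These hold for almost every $(r,\tau)$, and for almost every $r$ when $\tau=t$. The same lemma shows that $f_\tau=a(\alpha_\cdot,\zeta_\tau)$ satisfies $\frac12\|f_\tau\|^2=\sE(P,\zeta_\tau)$, which is bounded, and it gives the formula for $\sE(P,q)$. Substituting the second equation into the first, we get
\[f_\tau=\xi(P)+\int_\tau^1\big(\mathcal K_{\tau'}f_{\tau'}+M_{\cdot,\tau'}\,b(p,\zeta_{\tau'})\big)\dd\tau'.\]
Duhamel's formula gives $f_t=\Phi_t(\xi(P)-U(Q))$, as required.

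It remains to prove finiteness. Let $g(\tau)=E(P,\zeta_\tau,q)$, so that $g(1)=0$. At each rational $\tau\ge t$ where $g$ is limited, the first part applies to $(P,\zeta_\tau)$. Since $\|U(\zeta_\tau)\|^2\le C\sE(Q,q)$, it bounds $g(\tau)$ by a constant independent of $\tau$. By part 1 of Lemma \ref{lem:path}, $g$ cannot jump above this constant. So $g(t)$ is limited, and so is $E(p,P,Q)\le E(p,P,q)+g(t)$.
\end{proof}

\paragraph{The space of rays}
We set $h_t=\beta_t(\gamma_0,\gamma_1)$.

\begin{lem}\label{lem:onto}
For $s<t$, the contraction with centre $p$ is a bijection from $S_t$ to $S_s$, up to negligible sets. For rational times it multiplies the measure by the constant $\beta_{s/t}(\gamma_0,\gamma_t)=h_s/h_t$.
\end{lem}
\begin{proof}
The contraction is injective and maps $S_t$ into $S_s$. Its Jacobian determinant is a Borel function of the pair $(p,Q)$, bounded by \eqref{eq:J}. So only surjectivity has to be proved.

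Let $P\in S_s$ be typical. The maximal time of prolongation of a geodesic is also a Borel function of its ends. Hence the geodesic $\alpha$ from $p$ to $P$ extends beyond time $1$, as $\gamma$ does. By \eqref{eq:J} the pair $(p,\alpha_1)$ is typical. Let $S'_\tau$ be its slices, and let $t<t'<t''<1$.

By Lemma \ref{lem:overlap}, $S_{t''}\cap S'_{t''}$ is not negligible. For typical $Q$ in this set, Proposition \ref{pro:quad} shows that the events $Z$ at time $t'$ with $\sE(Z,Q)<\infty$ form a subset of full measure of both $S_{t'}$ and $S'_{t'}$. So these slices agree almost everywhere. The section of $(\alpha_t,\alpha_1)$ at time $t'$ and level $\eps^2$ is a non-negligible subset of $S'_{t'}$. It therefore contains some $Z\in S_{t'}$. Then $\sE(\alpha_t,q)\le\sE(\alpha_t,Z)+\sE(Z,q)<\infty$, that is, $\alpha_t\in S_t$.
\end{proof}

All the slices are thus identified with a single space of rays $\alpha$ issued from $p$. It carries a measure $\nu$ such that the measure of $S_t$ is $h_t\nu$.

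\begin{pro}\label{pro:linear}
There are an integer $k$ and a map $\xi$ from the rays to $\R^k$, such that $\xi_\#\nu$ is a Radon measure of full support and, for rational $s<t$ and typical rays $\alpha,\alpha'$,
\begin{align}\label{eq:quad}
\sE(\alpha_s,\alpha'_t)=\sq_{s,t}(\xi(\alpha')-\xi(\alpha)),\qquad\sE(\alpha_s,q)=\sq_{s,1}(\xi(\alpha)).
\end{align}
The $\sq_{s,t}$ are positive definite quadratic forms. Moreover $\sq_{s,1}(w)=\frac12\int_0^s|\Lambda_rw|^2\dd r$ for some linear maps $\Lambda_r:\R^k\to\R^{n(\gamma_r)}$.
\end{pro}
\begin{proof}
Fix a rational $s$. We first check that $U(\alpha_t)=\xi(\alpha_s)$ for $t>s$ and typical $\alpha$. Let $t'>t$, and let $\eta>0$ be standard. Sections along $\alpha$ provide non-negligible sets of $P'\in S_s$ with $\sE(P',\alpha_t)\le\eta$, and of $Q'\in S_{t'}$ with $\sE(\alpha_t,Q')\le\eta$. Then $\sE(P',Q')\le2\eta$ and $\sE(\alpha_s,Q')\le\eta$. For typical choices, Proposition \ref{pro:quad} shows that consecutive terms of
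\[U(\alpha_t),\quad\xi(P'),\quad U(Q'),\quad\xi(\alpha_s)\]
are at distance $O(\sqrt\eta)$. The identity follows.

Let $\V_s\subset L^2([0,s])$ be the support of the image of $\nu$ under $\alpha\mapsto\xi(\alpha_s)$. This image is finite on bounded sets, because $\|\xi(P)\|^2=2\sE(P,q)$. Take typical $t>s$, $Q\in S_t$ and $Q'\in\B(Q,L\eps)$, and let $\delta$ be the standard part of $\delta_Q(Q')/\eps$. By Lemma \ref{lem:mixed}, $a(\alpha_\cdot,Q')=a(\alpha_\cdot,Q)+M_{\cdot,t}\,\delta$ for typical $\alpha$. So $U(Q')=U(Q)-B_t\delta$. As $Q'$ and $L$ vary, $\delta$ takes a dense set of values in $\R^{n(\gamma_t)}$. Hence $\V_s$ is invariant under translation by the range of $B_t$, for almost every $t$. By the definition of $U$, it is contained in the closed span of these ranges. It is therefore equal to this span.

For typical $Q\in S_t$, the balls of the norm $\|\Phi_t\cdot\|$ centred at $U(Q)$ correspond in $S_s$ to the sections of $(p,Q)$. Their measures are uniformly doubling, by the remark after Proposition \ref{pro:vol}. A Hilbert space with a doubling measure of full support has finite dimension. So $\dim\V_s<\infty$.

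For $s<s'$, restriction to $[0,s]$ sends $\xi(\alpha_{s'})$ to $\xi(\alpha_s)$, so it maps $\V_{s'}$ onto $\V_s$. Let $t>s'$ and apply Lemma \ref{lem:overlap} to $q_1=\alpha_t$, $q_2=\alpha'_t$ and $P=\alpha_s$. For every standard $\eta>\sE(\alpha_s,\alpha'_t)$ it gives a non-negligible set of $Z\in S_{s'}$ with $\sE(Z,\alpha_t)+\sE(Z,\alpha'_t)\le C\eta$. By Proposition \ref{pro:quad},
\[\|\xi(\alpha_{s'})-\xi(\alpha'_{s'})\|\le C\|\xi(\alpha_s)-\xi(\alpha'_s)\|.\]
The restriction maps are thus isomorphisms. We use them to identify all the spaces $\V_s$ with $\R^k$. Now \eqref{eq:quad} is Proposition \ref{pro:quad}, and $\Lambda_r$ is evaluation at $r$.
\end{proof}

\paragraph{Geometric construction}
We can now compute mid sets. We regard $\xi$ as a function on each slice, and set $\xi(q)=0$.

\begin{proof}[Proof of Theorem \ref{thm:jacobi}]
Write $\sq_{s,t}(w)=\frac12\langle R_{s,t}^{-1}w,w\rangle$, and let $s<t<u\le1$ be rational. By the triangle inequality, $\sq_{s,u}$ is at most the infimal convolution of $\sq_{s,t}$ and $\sq_{t,u}$. If $Z$ lies at time $t$ on the geodesic between a typical pair $(P,Q)$, then $(P,Z)$ and $(Z,Q)$ are typical, so there is equality. Hence $R_{s,u}=R_{s,t}+R_{t,u}$ and
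\begin{align}\label{eq:mid}
\xi(Z)=L_0\,\xi(P)+L_1\,\xi(Q),\qquad L_0=R_{t,u}R_{s,u}^{-1},\quad L_1=R_{s,t}R_{s,u}^{-1}.
\end{align}
Statement 1 follows with $R_t=-R_{t,1}=-(\int_0^t\Lambda_r^T\Lambda_r\,\dd r)^{-1}$, a formula that makes sense for real $t$.

Let $u<1$. For typical $P\in S_s$ the pair $(P,q)$ is typical, and by Proposition \ref{pro:quad} its slices agree almost everywhere with those of $(p,q)$. Lemma \ref{lem:onto} for this pair and \eqref{eq:mid} give, for every Borel set $B\subset\R^k$,
\[h_t\,\xi_\#\nu\big(L_0\xi(P)+L_1B\big)=\beta_\lambda(\gamma_s,\gamma_u)\,h_u\,\xi_\#\nu(B).\]
The vectors $L_0\xi(P)$ are dense. So $\xi_\#\nu$ is translation invariant, hence a Lebesgue measure, and $\beta_\lambda(\gamma_s,\gamma_u)=h_t\det L_1/h_u$. The other formula in 2 is obtained in the same way, by contracting toward a typical $Q\in S_u$.

For 3 we need \eqref{eq:mid} for \emph{all} pairs in a product of two sets. Call a point of $S_s$, $S_t$ or $S_u$ \emph{good} if \eqref{eq:quad} holds between it and almost every point of the two other slices. Almost every point is good. Let $P,Z,Q$ be good points of these three slices. Taking the infimum of $\sE(P,Z')+\sE(Z',Q)$ over typical $Z'\in S_t$ gives
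\[\sE(P,Q)\le\sq_{s,u}(\xi(Q)-\xi(P)).\]
Taking the supremum of $\sE(P,Q')-\sE(Z,Q')$ over typical $Q'\in S_u$ gives $\sE(P,Z)\ge\sq_{s,t}(\xi(Z)-\xi(P))$. Similarly $\sE(Z,Q)\ge\sq_{t,u}(\xi(Q)-\xi(Z))$. The first inequality shows that all the mid points of $P$ and $Q$ belong to $S_t$. The three together show that the good mid points satisfy \eqref{eq:mid}.

Let $A_0,B_0\subset\R^k$ be compact convex sets with nonempty interior. Choose internally compact sets of good points $A\subset S_s\cap\xi^{-1}(A_0)$ and $B\subset S_u\cap\xi^{-1}(B_0)$ of nearly full measure. Up to a negligible set, $\M^\lambda(A,B)$ is contained in $S_t\cap\xi^{-1}(L_0A_0+L_1B_0)$. By transfer $\BM(K,N)$ applies to $A$ and $B$, with $\Theta\approx\d(\gamma_s,\gamma_u)$. It yields
\[\big(h_t|L_0A_0+L_1B_0|\big)^{1/N}\ge\sigma^{(1-\lambda)}_{K,N}\,(h_s|A_0|)^{1/N}+\sigma^{(\lambda)}_{K,N}\,(h_u|B_0|)^{1/N}.\]

The matrices $W=R_{s,u}^{-1}+Y$ and $W'=R_{s,t}^{-1}-R_{s,u}^{-1}$ are positive definite. So $W^{-1}W'$ is diagonalizable with positive eigenvalues. Let $A_0$ be a parallelepiped built on its eigenvectors, and let $B_0=R_{s,u}WA_0$. Then
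\[L_0A_0+L_1B_0=R_{s,t}(W'A_0+WA_0)=R_{s,t}(W'+W)A_0=(I+R_{s,t}Y)A_0.\]
This proves 3 for rational times, and for all times by continuity.

The conclusions only concern standard objects. The standard parts of the typical pairs $(p,q)$ form a set of full measure, so the theorem is proved.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We return to standard analysis, and assume that $\X$ is infinitesimally Hilbertian and satisfies $\BM(K,N)$.

\paragraph{Jacobian determinants of the contractions}
From Theorem \ref{thm:jacobi} we only keep one inequality, in which the Jacobi curve no longer appears.

\begin{pro}\label{pro:star}
The dimension $n(x)$ is almost everywhere equal to a constant $n$. For almost every $(x,y)$ the limits
\[m(x,y)=\lim_{t\to0}\frac{\beta_t(x,y)}{t^n}\in]0,\infty[,\qquad\kappa(x,y)=\lim_{t\to0}\frac{1-\beta_{1-t}(y,x)}t\]
exist. With $\co$ and $\si$ evaluated at $\d(x,y)$, they satisfy
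\begin{align}\label{eq:star}
\Big(\frac{\lambda^n}{m(x,y)}\Big)^{1/N}\le\co+\frac\si N\big(n\lambda-\kappa(x,y)\big)\qquad\text{for every }\lambda>0.
\end{align}
\end{pro}
\begin{proof}
Let $\gamma$ be as in Theorem \ref{thm:jacobi}, let $s\in]0,1[$, and let $Y$ be symmetric. For $s'$ near $s$ we have
\[I+R_{s,t}Y=(I+R_{s',t}Y')(I+R_{s,s'}Y),\]
where $Y'=Y(I+R_{s,s'}Y)^{-1}$ is symmetric. By statement 3, $(h_t\det(I+R_{s,t}Y))^{1/N}$ is therefore semiconcave near $s$, and has a right derivative at $s$. Taking $Y=0$, then $Y=I$, then any $Y$, we find that $h$ and $R$ have right derivatives $h'$ and $G\ge0$ at $s$.

Let $u=s+T$ and $\kappa=T(\tr(GR_{s,u}^{-1})-h'/h_s)$. We apply statement 3 with $Y=W-R_{s,u}^{-1}$ and differentiate at $t=s$. For every positive definite $W$ we obtain
\begin{align}\label{eq:W}
\Big(\frac{h_u}{h_s}\det R_{s,u}\det W\Big)^{1/N}\le\co+\frac\si N\big(T\tr(GW)-\kappa\big).
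\end{align}
If $G$ had a kernel, we could let $\det W\to\infty$ while keeping $\tr(GW)$ bounded. So $G$ is invertible at every time, and $k\le n(\gamma_r)$ for almost every $r$.

Let $s,u$ be rational and $(x,y)=(\gamma_s,\gamma_u)$. Almost every pair is of this form. By statement 2, $\kappa=\kappa(x,y)$ and $t^{-k}\beta_t(x,y)$ tends to $h_s\det(TG)/(h_u\det R_{s,u})$. The choice $W=\lambda(TG)^{-1}$ gives \eqref{eq:star}, with $k=k(x,y)$ in place of $n$.

It remains to identify $k$. If $k(x,y)=k_0$ for a non-negligible set of $y$, we contract this set toward $x$, and Fatou's lemma gives
\begin{align}\label{eq:dens}
\liminf_{r\to0}r^{-k_0}\mu(\B(x,r))>0.
\end{align}
On the other hand, the image of $\mu$ under a chart is absolutely continuous \cite{DMR}, so that $\limsup_{r\to0}r^{-n(x)}\mu(\B(x,r))<\infty$ almost everywhere. Hence $n(\gamma_s)\le k\le n(\gamma_r)$ for all rational $s$ and almost every $r$. Since $\gamma_r$ has a locally bounded density, $n(\gamma_r)\to n(\gamma_s)$ in measure as $r\to s$. So $k=n(\gamma_s)$ for every rational $s$, and $n(x)=k=n(y)$.
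\end{proof}

By \eqref{eq:dens} and the bound that follows it, $\X$ is an $n$-dimensional Lipschitz differentiability space whose lower and upper $n$-densities are positive and finite almost everywhere. Such a space is $n$-rectifiable, by a theorem of Bate and Li \cite[Theorem 1.2]{BL}. With Kirchheim's theorem \cite{Ki} we get the following picture at almost every $x$. The map $\delta_x$ is bi-Lipschitz on a set of density one, $\delta_x/r$ is asymptotically an isometry for $\d/r$, and it sends $r^{-n}\mu$ in the limit to $\theta(x)$ times the Lebesgue measure, where $0<\theta(x)<\infty$.

Let $\omega_n$ be the volume of the unit ball of $\R^n$. For almost every $x$, all $w\in\R^n$ and all $r>0$ we have
\begin{align}\label{eq:bishop}
\int_{\{y:\,|\nabla c_y(x)-w|\le r\}}m(x,y)\,\dd\mu(y)\le\theta(x)\,\omega_nr^n.
\end{align}
Indeed, on bounded sets the map $y\mapsto\delta_x(\M^t(x,y))/t$ sends $t^{-n}\beta_t(x,\cdot)\mu$ to a measure which is asymptotically at most $\theta(x)$ times the Lebesgue measure. By Lemma \ref{lem:vel} this map converges to $-\nabla c_y(x)$, and Fatou's lemma applies.

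\paragraph{An Alexandrov--Bakelman--Pucci estimate}
The next lemma is a lower bound to be compared with \eqref{eq:bishop}. It adapts the classical contact set argument, for which we refer to \cite{Ca}. For $\eta>0$ we consider the convex increasing function $\Psi(z)=\max((z_+/n)^n,\eta\exp z)$.

\begin{lem}\label{lem:abp}
Almost every $x$ has the following property. Let $f\ge0$ be Lipschitz near $x$, with $f(x)=0$ and $\Delta f\le\psi$, where $\psi$ is bounded from above. Let $A$ have density one at $x$. Then
\[\liminf_{r\to0}\;r^{-n}\int_{A\cap\B(x,\sqrt r)\cap\{|\nabla f|\le r\}}\Psi(\psi)\,\dd\mu\ge\theta(x)\,\omega_n.\]
\end{lem}
\begin{proof}
We take $x$ as above, and a Lebesgue point of the Gram matrix and of the Laplacians of its chart. We read $f_r=f/r^2$ and $\Psi(\psi)$ on $\R^n$ through $\delta_x/r$. By \eqref{eq:harnack} and the Poincar\'e inequality, any sequence $r\to0$ has a subsequence along which $f_r\to F\ge0$ in $L^1_{\mathrm{loc}}$ and $\Psi(\psi)\to H$ weakly-$*$. The average of $F$ on the ball $B_\rho$ centred at $0$ is $O(\rho^2)$.

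Let $F_\rho$ and $H_\rho$ be the mollifications of $F$ and $H$. We test $\Delta f\le\psi$ with the mollifier composed with $\delta_x/r$, and integrate by parts. The terms containing the Laplacians of the chart vanish in the limit. With Jensen's inequality we obtain $\Psi(\Delta F_\rho)\le H_\rho$. In particular $\Delta F$ is a measure.

Fix $0<a<a'<1$ and a small $\vartheta>0$. For $|w|\le a$, let $z$ minimize $F_\rho(z)+\frac\vartheta2|z|^2-\langle w,z\rangle$. Comparison with $z=0$ gives
\[|\nabla F_\rho(z)|^2=|w-\vartheta z|^2\le a^2+2\vartheta F_\rho(0).\]
So $|\nabla F_\rho(z)|\le a'$ and $|z|\le2/\vartheta$ when $\rho$ is small. At $z$ the matrix $\nabla^2F_\rho+\vartheta I$ is nonnegative. Its determinant is at most $(\Delta F_\rho/n+\vartheta)^n$, hence at most $(1+C\vartheta)H_\rho(z)$ because $\Psi(-1)>0$. We apply the area formula to $z\mapsto\nabla F_\rho(z)+\vartheta z$ and let $\rho\to0$. This gives
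\[\omega_na^n\le(1+C\vartheta)\int_{B_{2/\vartheta}\cap\{|\nabla F|\le a'\}}H.\]

Since $\Delta F$ is a measure, $F$ agrees with a $\mathcal C^2$ function outside a set of arbitrarily small measure \cite{ABC}. So \eqref{eq:trunc} shows that $\nabla f/r\to\nabla F$ locally in measure. Along the subsequence, the lower limit in the statement is therefore at least $\theta(x)\omega_na^n/(1+C\vartheta)$. We let $\vartheta\to0$ and $a\to1$.
\end{proof}

\paragraph{Jacobian determinant of an optimal transport}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Pi$ be an optimal geodesic plan between compactly supported probability measures $\rho_0\mu$ and $\rho_1\mu$. By Kantorovich duality it is concentrated on the rays of a potential $\varphi$. By \eqref{eq:J}, its marginals have densities $\rho_t$, and for almost every $\gamma$ the function $z(t)=\rho_t(\gamma_t)^{-1/N}$ has a version that is locally Lipschitz on $]0,1[$ and lower semicontinuous at $0$ and $1$. The Jacobian determinant of $\gamma_s\mapsto\gamma_u$ is $(z(u)/z(s))^N$. With the notation of Lemma \ref{lem:vel}, $\kappa_s(\gamma_s)=Nz'(s)/z(s)$ wherever $z$ is differentiable.

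Fix $0<s<u<1$ and $T=u-s$. We claim that for almost every $\gamma$, with $\co$ and $\si$ evaluated at $\d(\gamma_s,\gamma_u)$,
\begin{align}\label{eq:claim}
\frac{z(u)}{z(s)}\le\co+\frac\si N\,T\kappa_s(\gamma_s).
\end{align}
Let $Z>0$, and let $\mathcal G$ be a compact set of rays of the plan on which the right-hand side is continuous and smaller than $Z$, and on which $\theta(\gamma_s)$ is bounded. Let $\mathcal G_s$ and $\mathcal G_u$ be its sets of positions at times $s$ and $u$. For $\gamma\in\mathcal G$ and $y=\gamma_u$, the function
\[f_y=T\varphi_s+c_y-T\varphi_u(y)\]
is nonnegative and vanishes at $\gamma_s$. By Lemma \ref{lem:vel}, $\Delta f_y\le\psi_y$, where $\psi_y=T\kappa_s+\kappa(\cdot,y)\le C$.

Let $x\in\mathcal G_s$ be close to $\gamma_s$, with $(x,y)$ as in Proposition \ref{pro:star}. If $\psi_y(x)>0$, then \eqref{eq:star} with $n\lambda=\psi_y(x)$ gives $(\psi_y(x)/n)^n\le Z^Nm(x,y)$. With $\lambda=1$ it gives $m(x,y)\ge(C+C|\psi_y(x)|)^{-N}$ in all cases. If the parameter $\eta$ of $\Psi$ is small enough, we thus have
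\[\Psi(\psi_y(x))\le Z^Nm(x,y).\]
We apply Lemma \ref{lem:abp} at $\gamma_s$, with $A=\mathcal G_s$, and integrate in $y$. Since $\nabla f_y=T\nabla\varphi_s+\nabla c_y$, Fatou's lemma, Fubini's theorem and \eqref{eq:bishop} give
\begin{align*}
\omega_n\int_{\mathcal G_u}\theta(\gamma_s)\,\dd\mu(y)&\le Z^N\liminf_{r\to0}r^{-n}\int_{\mathcal G_s}\int_{\{y:\,|\nabla c_y(x)+T\nabla\varphi_s(x)|\le r\}}m(x,y)\,\dd\mu(y)\,\dd\mu(x)\\
&\le Z^N\omega_n\int_{\mathcal G_s}\theta\,\dd\mu.
\end{align*}
The same holds for every compact subset of $\mathcal G$. So the Jacobian determinant of $\gamma_s\mapsto\gamma_u$ is at most $Z^N$ almost everywhere on $\mathcal G$. By Lusin's theorem, and letting $Z$ range over the positive rationals, we obtain \eqref{eq:claim}.

Let $\ell$ be the speed of $\gamma$. By Fubini's theorem, for almost every $\gamma$, almost every $s$ and all small rational $T>0$,
\[z(s+T)\le\co(T\ell)\,z(s)+T\,\si(T\ell)\,z'(s).\]
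We integrate against a nonnegative test function of $s$, divide by $T^2$ and let $T\to0$. This gives $z''+\frac{K\ell^2}Nz\le0$ in the sense of distributions. With the semicontinuity at the ends, it follows that
\[\rho_t(\gamma_t)^{-1/N}\ge\sigma^{(1-t)}_{K,N}(\ell)\,\rho_0(\gamma_0)^{-1/N}+\sigma^{(t)}_{K,N}(\ell)\,\rho_1(\gamma_1)^{-1/N}.\]
This is the pointwise form of the reduced condition $\CD^*(K,N)$ \cite{BS}. On a non-branching space it is equivalent to $\CD(K,N)$, by the theorem of Cavalletti and Milman \cite{CM} and its extension to infinite measures \cite{LiZ}. Hence $\X$ is an $\RCD(K,N)$ space.
\end{proof}

\section{Brunn--Minkowski inequalities and non-Riemannian spaces}

The curve $R$ of Theorem \ref{thm:jacobi} plays the role of the Jacobi curve of a normal geodesic \cite{ABR}, and statement 2 is the analogue of the formula for subRiemannian distortion coefficients in \cite{BR}. In that setting the size of $R$ is the dimension of the manifold, while the rank of $\dot R$ is the rank of the distribution. Inequality \eqref{eq:W} forbids any difference between the two. This is the form taken here by Juillet's obstruction. The principle of testing the inequality on two infinitesimal sets, adapted to the linearized mid point map, comes from \cite{Ju09,Ju} and \cite{MPR1}. In those papers the linearization is provided by the smooth structure.

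Rizzi and Stefani \cite{RS}, and then Navarro and Pan \cite{NP} for arbitrary Radon measures of full support, proved that a subRiemannian manifold satisfying $\CD(K,N)$ is Riemannian. By Theorem \ref{thm:main} and \cite{LLP}, their statements hold with $\BM(K,N)$ in place of $\CD(K,N)$ on complete manifolds, for finite $N$. More generally, any obstruction to $\RCD(K,N)$ in an infinitesimally Hilbertian space now yields two sets whose mid set is too small.

Within the $\RCD$ class, rectifiability is due to Mondino and Naber \cite{MN} and non-branching to Deng \cite{De}, whose work builds on the excess estimates of Colding and Naber \cite{CN}. These proofs use the Bochner inequality, which in our situation is only obtained at the end. Under $\MCP(K,N)$, S.~Li \cite{LiS} proved rectifiability when the upper $N$-density is finite, also by means of \cite{BL}. The Heisenberg group shows that some additional assumption is needed there. The Brunn--Minkowski inequality provides one that puts no restriction on the density.

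Magnabosco, Portinale and Rossi \cite{MPR2} proved that $\CD(K,N)$ is equivalent, on essentially non-branching spaces, to a strong Brunn--Minkowski inequality in which the mid set is replaced by the support of the optimal interpolation. Their question on the ordinary inequality concerns all essentially non-branching spaces. Theorem \ref{thm:main} answers it for the infinitesimally Hilbertian ones. We do not treat the Finslerian case, since Lemmas \ref{lem:branch} and \ref{lem:mixed} both rely on the linearity of the Laplacian.

\end{document}
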